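\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\title{On the Local Linearization Problem of Cairns and Ghys}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a lattice $\Gamma$ in $\SL(n,\R)$, $n\ge3$, consider an action of $\Gamma$ by germs of diffeomorphisms of $\R^n$ fixing the origin. For $\Gamma=\SL(n,\Z)$, Cairns and Ghys proved that such an action is linearizable if it is real analytic. We remove the analyticity: every $C^\infty$ action of every such lattice is $C^\infty$ linearizable. For $\SL(n,\Z)$ we prove more. Every $C^r$ action with $r>1$ is $C^r$ linearizable, with no loss of regularity, and this fails for $r=1$. The same holds for subgroups of finite index, provided that $r\ge2$ when $n=3$.
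\end{abstract}

\maketitle

\section{Introduction}

A linearization theorem reduces the dynamics near a fixed point to linear algebra. For a single hyperbolic diffeomorphism the classical results are those of Sternberg \cite{St} and Hartman \cite{Ha}. For a group one needs a chart in which all the elements are linear at once. Such a chart is hard to obtain from the classical theorems, because a saddle has an infinite dimensional family of linearizations and nothing singles out the right one.

Let us fix the terminology. A {\it $C^r$ action} of a group $\Gamma$ on $(\R^m,0)$ is a homomorphism $\gamma\mapsto f_\gamma$ into the group of germs at $0$ of $C^r$ diffeomorphisms fixing $0$. If $r$ is finite and not an integer, $C^r$ denotes the usual H\"older class. The {\it linear part} of the action is the representation $L_\gamma=Df_\gamma(0)$. The action is {\it $C^r$ linearizable} if there is a $C^r$ germ $R$ with $R(0)=0$, $DR(0)=I$ and
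\begin{equation}\label{lin}
L_\gamma\circ R=R\circ f_\gamma\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

Analytic actions of connected semisimple Lie groups are linearizable, by Guillemin and Sternberg \cite{GS} and Kushnirenko \cite{Ku}. Cairns and Ghys \cite{CG} took up the problem for smooth actions and for lattices. Their results include the following.

\begin{theorem}[Cairns--Ghys]\label{CG}\
\begin{enumerate}
\item[(a)] For $n\ge2$, every $C^\infty$ action of the Lie group $\SL(n,\R)$ on $(\R^n,0)$ is $C^\infty$ linearizable.
\item[(b)] For $n\ge3$, every analytic action of $\SL(n,\Z)$ on $(\R^m,0)$ is analytically linearizable.
\item[(c)] Some $C^\infty$ action of $\SL(3,\Z)$ on $(\R^8,0)$ is not even topologically linearizable, and some analytic action of $\SL(2,\Z)$ on $(\R^2,0)$ is not linearizable.
\end{enumerate}
\end{theorem}

Part (b) is an ingredient in the rigidity theorem of Katok and Rodriguez Hertz \cite{KRH} for analytic actions on the torus. Rodriguez Hertz and Wang \cite{RHW} have recently proved a superrigidity theorem for cocycles of analytic germs, which contains (b) for every lattice in $\SL(n,\R)$, $n\ge 3$. These proofs establish the convergence of a formal series. They give no information about infinitely flat terms, and (c) shows that smooth actions can behave differently.

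This leaves open the lattice analog of (a), that is, the case of smooth actions in dimension $m=n$. As far as we know, it was undecided even for $C^\infty$ actions of $\SL(3,\Z)$ on $(\R^3,0)$. Our answer, in brief, is this.

\medskip
{\it In dimension $n\ge3$, a lattice of $\SL(n,\R)$ acts linearly near any fixed point, in suitable smooth coordinates.}
\medskip

The precise statements follow.

\begin{theorem}\label{A}
Let $n\ge3$ and let $\Gamma$ be a lattice in $\SL(n,\R)$. Every $C^\infty$ action of $\Gamma$ on $(\R^n,0)$ is $C^\infty$ linearizable.
\end{theorem}

\begin{theorem}\label{B}
Let $n\ge3$, let $\Gamma$ have finite index in $\SL(n,\Z)$, and let $1<r\le\infty$. If $n=3$ and $\Gamma\neq\SL(3,\Z)$, assume that $r\ge2$. Every $C^r$ action of $\Gamma$ on $(\R^n,0)$ is $C^r$ linearizable.
\end{theorem}

{\bf Remarks.}
\begin{enumerate}
\item The action is given only by germs. It need not extend to a manifold or preserve a volume, and nothing is assumed about its linear part.

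\item Theorem \ref{B} is false for $r=1$. Let $\chi(x)=x\log(1/\|x\|)$, with the Euclidean norm, and put $f_\gamma=\chi\circ\gamma\circ\chi^{-1}$. Since $D\chi(x)=\log(1/\|x\|)(I+o(1))$, each $f_\gamma$ is $C^1$, with $Df_\gamma(0)=\gamma$. Take $\gamma=A\oplus I$ with $A\in \SL(2,\Z)$, and $v\ne0$ with $\gamma v=\mu v$, $0<\mu<1$. Then $f_\gamma^j(\chi(v))$ has size comparable to $j\mu^j$. Every orbit of $\gamma$ which tends to $0$ is $O(\mu^j)$, so there is no bi-Lipschitz linearization.

We do not know whether the restriction $r\ge2$ for proper subgroups of $\SL(3,\Z)$ is needed. For lattices not covered by Theorem \ref{B} we treat only $r=\infty$.

\item The method for Theorem \ref{B} comes from Newhouse's proof \cite{N} of a $C^{1,\alpha}$ version of Hartman's theorem. He regards (\ref{lin}) as a linear equation. He first makes the map exactly linear on the invariant subspaces where the relevant operator would fail to contract, and then uses estimates weighted by the distance to those subspaces. Here that role is played by the coordinate axes, near which the Euclidean algorithm stalls. Lemma \ref{disc} is a form of the estimate behind \cite[Theorem 3.1]{N}, and our first smooth piece of the conjugacy comes from a matrix which is bi-circular in his sense.

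\item Several other ideas are borrowed. The displacement argument in Lemma \ref{curve} is in the style of Thurston \cite{Th}, Stowe \cite{Sto} and McCarthy \cite{Mc}. Lemma \ref{extend} is a variant of the reduction argument of Nielsen, Magnus and Silvester; see \cite[\S10]{Mi}. Building a conjugacy from rational points and proving smoothness along expanding lines are familiar from the work of Hurder \cite{Hu} and Katok and Lewis \cite{KL} on tori. Section \ref{others} applies Sternberg's method for flat terms on the suspension. Lemma \ref{field} there is close to the description of horospherical limit points by Avramidi and Morris \cite{AM}.

\item Section \ref{linear} contains reductions and an outline. Theorem \ref{B} is proved in Sections \ref{expanding}--\ref{proofB}, and Theorem \ref{A} in Section \ref{others}. Section \ref{manifolds} concerns actions on manifolds.
\end{enumerate}

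\section{The Associated Linear Equation}\label{linear}

We use two standard results.

\begin{enumerate}
\item[(M)] (Margulis \cite[Chapters VII and IX]{Ma}.) A lattice $\Gamma<\SL(n,\R)$, $n\ge3$, is finitely generated, and $H^1(\Gamma,V)=0$ for every finite dimensional real representation $V$. On some subgroup of finite index, a homomorphism $\Gamma\to\mathrm{GL}(n,\R)$ is trivial, or conjugate to $\gamma\mapsto\gamma$, or conjugate to $\gamma\mapsto(\gamma^{\top})^{-1}$.
\item[(T)] (Thurston \cite{Th}.) If $\Lambda$ is finitely generated and $\mathrm{Hom}(\Lambda,\R)=0$, then every $C^1$ action of $\Lambda$ on $(\R^m,0)$ with trivial linear part is trivial.
\end{enumerate}

Equation (\ref{lin}) asks for a common fixed point of the linear operators
\[ R\longmapsto L_\gamma^{-1}\circ R\circ f_\gamma . \]
They define a right action of $\Gamma$ on the affine space of $C^r$ germs with $R(0)=0$ and $DR(0)=I$. The barycenter of a finite orbit is fixed. Hence {\it it suffices to linearize a subgroup of finite index}.

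If the linear part has finite image, we are done by (T). Otherwise we use (M). After passing to finite index, changing coordinates linearly, and possibly replacing $\Gamma$ by its inverse transpose, we may assume
\begin{equation}\label{std}
Df_\gamma(0)=\gamma\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
In Theorem \ref{B}, the congruence subgroup theorem \cite{BMS} lets us also assume that $\Gamma$ is a principal congruence subgroup $\Gamma(N)$ of $G=\SL(n,\Z)$. If the original group is $G$, we can keep $N=1$. Indeed, if $L_\gamma=\gamma$ on $\Gamma(N)$, then $g^{-1}L_g$ commutes with $\Gamma(N)$ for every $g\in G$. So it is a scalar character of $G$, and $G$ is perfect.

The following formal statement is well known; compare \cite{CG}.

\begin{lemma}\label{formal}
If $j\le r$ is an integer, a polynomial change of coordinates tangent to the identity makes the $j$-jet of every $f_\gamma$ linear. If $r=\infty$, a smooth change makes every $f_\gamma-\gamma$ infinitely flat at $0$.
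\end{lemma}

\begin{proof}
Suppose that $f_\gamma=\gamma+p_\gamma+o(|x|^j)$, with $p_\gamma$ homogeneous of degree $j\ge2$. Then $p_\gamma\circ\gamma^{-1}$ is a cocycle, so (M) gives $p$ with $p_\gamma=\gamma\circ p-p\circ\gamma$. Conjugation by $I+p$ removes $p_\gamma$. Now use induction, and Borel's lemma if $r=\infty$.
\end{proof}

For Theorem \ref{B} we construct $\Phi=R^{-1}$, which has to satisfy $\Phi\circ\gamma=f_\gamma\circ\Phi$. The plan is as follows.

{\bf Step 1:} We show that the stabilizer of a coordinate vector fixes a curve. We then straighten these curves, so that the action becomes linear on the axes.

{\bf Step 2:} For each small $t>0$ we solve the equation exactly on the finite set of points $tm$ in a fixed cube, where $m$ is a primitive integer vector. A weighted estimate for $\Phi-I$ holds uniformly in $t$.

{\bf Step 3:} Letting $t\to0$ gives a closed invariant relation. Over a suitable plane it is the graph of a smooth map.

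{\bf Step 4:} Expanding segments of that plane spreads the smoothness to a dense set of segments in many directions. This forces $\Phi$ to be $C^r$.

\medskip
Until the end of Section \ref{proofB}, $|\cdot|$ is the maximum norm on $\R^n$ or an associated operator norm, and $C$ denotes various constants. We put $\alpha=\min(1,r-1)$. For finite $r$ we write
\[ r=k+\theta,\qquad k\in\Z,\quad 0<\theta\le1 . \]
For $r=\infty$ we let $k\ge2$ be arbitrary and $\theta=1$. Thus each $f_\gamma$ is $C^{1,\alpha}$ and $C^{k,\theta}$ on a closed ball about $0$.

\section{An Estimate for Expanded Discs}\label{expanding}

Let $D$ be the closed ball of radius $h\le1$ about $0$ in a Euclidean space, and let $J$ be a linear map of that space with norm at most $\lambda^{-1}<1$. Let $\cT$ be a finite set of $C^{k,\theta}$ maps from a closed ball about $0$ in $\R^n$ to $\R^n$, each satisfying
\begin{equation}\label{bunch}
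\sup|DT|\le\tfrac12\lambda^{1+\alpha}.
\end{equation}

\begin{lemma}\label{disc}
Given $M$, there is $h_0>0$, independent of $k$, with the following property. Suppose that $h\le h_0$ and that a finite or infinite sequence of maps $\sigma_j:D\to\R^n$ satisfies
\[ \sup|\sigma_j|\le Mh,\qquad \sigma_{j+1}=T_j\circ\sigma_j\circ J,\qquad T_j\in\cT . \]
If $\sigma_0$ has $C^{k,\theta}$ norm at most $M_0$, then the $C^{k,\theta}$ norms of the $\sigma_j$ are bounded in terms of $M_0$, $M$, $k$ and $\cT$, uniformly in $j$ and $h$.
\end{lemma}

\begin{proof}
Let $H_j$ be the $\alpha$-H\"older constant of $D\sigma_j$. For $0<\rho\le h$, each point of $D$ lies in a ball of radius $\rho$ contained in $D$. Taylor's formula on that ball gives $|D\sigma_j|\le 2Mh/\rho+2H_j\rho^\alpha$. Taking $\rho=\min(h,(h/H_j)^{1/(1+\alpha)})$, we get
\[ \sup|D\sigma_j|^{1+\alpha}\le C(1+h^\alpha H_j). \]
By the chain rule and (\ref{bunch}),
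\[ H_{j+1}\le\lambda^{-1-\alpha}\bigl(\sup|DT_j|\,H_j+C\sup|D\sigma_j|^{1+\alpha}\bigr)\le(\tfrac12+Ch^\alpha)H_j+C . \]
Choose $h_0$ so that the last coefficient is at most $3/4$. Then $H_j$ and $D\sigma_j$ are bounded, which settles $k=1$.

If $k\ge2$, then $\alpha=1$. For $2\le i\le k$, the derivative $D^i\sigma_{j+1}$ is the sum of $DT_j\cdot D^i\sigma_j\cdot J^{\otimes i}$ and terms involving only lower derivatives of $\sigma_j$. Once those are bounded, we have $\sup|D^i\sigma_{j+1}|\le\frac12\sup|D^i\sigma_j|+C$. So all derivatives up to order $k$ are bounded. The same inequality then holds for the $\theta$-H\"older constant of $D^k\sigma_j$.
\end{proof}

\section{Preliminary Normalizations}\label{prelim}

In this section and the next, $\Gamma=\Gamma(N)$ and (\ref{std}) holds. By the hypotheses of Theorem \ref{B}, we have $n\ge4$, or $N=1$, or $r\ge2$. Let $\Lambda$ be the principal congruence subgroup of level $N$ in $\SL(n-1,\Z)$. We write points as $x=(w,z)\in\R^{n-1}\times\R$, and identify $A\in\Lambda$ with $A\oplus1\in\Gamma$.

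\subsection{Expanding matrices}

\begin{lemma}\label{expand}
Let $V$ be a finite dimensional normed representation of $\SL(n-1,\R)$ with no nonzero fixed vector. There is a finite set $\cA\subset\Lambda$ such that, for any $T,T'\in V$, some $A\in\cA$ satisfies $|A^{\pm1}T|\ge3|T|$ and $|A^{\pm1}T'|\ge3|T'|$ for both signs.
\end{lemma}

\begin{proof}
Let $T,T'$ be unit vectors, and let $U\in\Lambda$ be a nontrivial unipotent. The conjugates of $U$ generate $\SL(n-1,\R)$. So the $g$ for which $gUg^{-1}$ fixes $T$ or $T'$ form a proper subvariety. Since $\Lambda$ is Zariski dense, some unipotent $U'\in\Lambda$ fixes neither vector. Then $U'^jT$ and $U'^jT'$ are nonconstant polynomials in $j$. A large power of $U'$ therefore works on a neighborhood of $(T,T')$, and compactness finishes the proof.
\end{proof}

\subsection{The fixed curve of a stabilizer}

\begin{lemma}\label{curve}
The germ of the fixed set of the stabilizer of $e_n$ in $\Gamma$ is a $C^r$ curve tangent to $e_n$.
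\end{lemma}

\begin{proof}
The stabilizer is generated by $\Lambda$ and the maps $u_\xi(w,z)=(w,z+\xi\cdot w)$, $\xi\in N\Z^{n-1}$. Write $f_\xi$ for the germ attached to $u_\xi$. We have
\begin{equation}\label{rel}
f_\xi f_\eta=f_{\xi+\eta},\qquad f_\xi f_A=f_Af_{A^\top\xi}.
\end{equation}
By the Implicit Function Theorem, the equations $(f_{Ne_j}x-x)_n=0$, $j<n$, define a $C^r$ curve $\cC$ tangent to $e_n$. Let $c(z)$ be its point with last coordinate $z$. For $y$ near $0$,
\begin{equation}\label{dist}
|y-c(y_n)|\le C\max_j|(f_{Ne_j}y-y)_n| .
\end{equation}
The curve contains the fixed set, and we must prove that it is fixed.

\medskip
{\it The maps $f_\xi$ fix $\cC$.} For $x=c(z)$, define a square matrix $T=T(z)$ by $f_{Ne_j}x-x=(NTe_j,0)$. Then $T(z)=o(z)$. As $z\to0$, for fixed $\xi$ and $\eta$,
\[ f_{\xi+\eta}x-x=(f_\xi x-x)+(u_\xi+o(1))(f_\eta x-x). \]
By induction, for each fixed $\xi$,
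\[ f_\xi x-x=\bigl(T\xi+o(|T|),\,O(|T|)\bigr). \]
For $\xi=Ne_i$ and $\eta=Ne_j$, the last coordinate of $f_{\xi+\eta}x-x$ is $\xi\cdot T\eta+o(|T|)$. Exchanging $\xi$ and $\eta$ gives $T-T^\top=o(|T|)$.

Fix $A\in\Lambda$, and put $y=f_Ax$ and $\beta_A(z)=y_n$. The germ $\beta_A$ is $C^1$, fixes $0$, and has derivative $1$ there. By (\ref{rel}),
\[ f_\xi y-y=(A+o(1))(f_{A^\top\xi}x-x)=\bigl(ATA^\top\xi+o(|T|),\,O(|T|)\bigr). \]
So (\ref{dist}) gives $|y-c(\beta_Az)|=O(|T|)$. The first $n-1$ components of $f_\xi-I$ have derivative $o(1)$. It follows that
\begin{equation}\label{tensor}
T(\beta_Az)=AT(z)A^\top+o(|T(z)|),\qquad \beta_{A^{-1}}\beta_Az=z+O(|T(z)|).
\end{equation}
Since $\beta_{A^{-1}}$ is increasing, either $\beta_Az\le z$ or $\beta_{A^{-1}}z\le z+C|T(z)|$.

Suppose that $T(z_0)\ne0$ for a small $z_0>0$. Apply Lemma \ref{expand} to the representation on symmetric matrices, and choose between $A$ and $A^{-1}$ at each step. As long as the points remain small, we obtain $z_j>0$ with
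\[ |T(z_{j+1})|\ge2|T(z_j)|,\qquad z_{j+1}\le z_j+C|T(z_j)| . \]
Then $z_{j+1}\le z_0+2C|T(z_j)|\le z_0+z_j/2$. So $z_j\le2z_0$ for every $j$, while $|T(z_j)|\to\infty$. This is impossible. The same argument applies for $z_0<0$, and so $T=0$ near $0$.

Thus $\cC$ is the fixed set of the $f_\xi$. It is invariant under $\Lambda$, which acts on it by the germs $\beta_A$. If $n\ge4$ or $N=1$, then $\mathrm{Hom}(\Lambda,\R)=0$, and (T) completes the proof.

\medskip
{\it The case $n=3$, $r\ge2$.} We shall find an invariant affine structure on $\cC$. Choose $C^r$ coordinates, tangent to the identity, in which $c(z)=(0,z)$.

Let $M_\xi(z)$ be the upper left $2\times2$ block of $Df_\xi(0,z)$. It is multiplicative in $\xi$. Define a linear map $S(z)$ from $\R^2$ to matrices by $S(z)Ne_j=M_{Ne_j}(z)-I$. Then $M_\xi=I+S\xi+o(|S|)$. Differentiating the second relation in (\ref{rel}) gives
\[ S(\beta_Az)\xi=A\,\bigl(S(z)A^\top\xi\bigr)A^{-1}+o(|S(z)|). \]
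This representation has no fixed vector, since $-I$ acts by $-1$. One of $\beta_A^{\pm1}$ does not increase $|z|$, so the preceding iteration shows that $S=0$ near $0$.

Consequently, as $w\to0$,
\[ f_\xi(w,z)=\bigl(w+p_\xi(z)[w],\ z+l_\xi(z)w+q_\xi(z)[w]\bigr)+o(|w|^2). \]
Here $p_\xi,q_\xi$ are quadratic in $w$ and continuous in $z$, and $l_\xi$ is $C^1$ in $z$. By (\ref{rel}), $p_\xi$ and $l_\xi$ are additive in $\xi$. In particular $l_\xi(z)w=\xi\cdot\hat w$, where $\hat w=E(z)w$ and $E(0)=I$. At $x=(w,z)$ we compute
\begin{align*}
f_\xi x-x&=(\xi\cdot\hat w)\,e_3+O(|w|^2),\\
f_\xi^2x-2f_\xi x+x&=\kappa_z(\xi,\hat w)\,e_3+o(|w|^2),
\end{align*}
where $\kappa_z(\xi,\hat w)=(l_\xi'(z)w)(l_\xi(z)w)+l_\xi(z)p_\xi(z)[w]$. This is a polynomial of bidegree $(2,2)$ in $(\xi,\hat w)$, and it is continuous in $z$.

The map $f_A$ sends $x,f_\xi x,f_\xi^2x$ to $y,f_\eta y,f_\eta^2y$, where $y=f_Ax$ and $\xi=A^\top\eta$. Write $\beta=\beta_A$. Comparing first differences shows that $\hat w$ is replaced, to first order, by $\beta'(z)A\hat w$. Comparing second differences by Taylor's formula gives
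\[ \beta'(z)^2\,\kappa_{\beta(z)}\bigl((A^\top)^{-1}\xi,A\hat w\bigr)=\beta'(z)\,\kappa_z(\xi,\hat w)+\beta''(z)\,(\xi\cdot\hat w)^2 . \]
Finitely many $\xi$ determine this identity, so it holds for all $\xi$ on one interval of $z$.

By complete reducibility, there is an $\SL(2,\R)$-invariant linear functional on polynomials of bidegree $(2,2)$ which equals $1$ on $(\xi\cdot\hat w)^2$. Let $\nu(z)$ be its value on $\kappa_z$. Then
\[ (\beta')^2\,\nu\circ\beta=\beta'\nu+\beta'' . \]
Let $\tau$ solve $\tau''=-\nu\tau'$ with $\tau(0)=0$ and $\tau'(0)=1$. The last identity shows that $\tau\circ\beta$ solves the same initial value problem. Hence $\beta$ is the identity.
\end{proof}

\subsection{Linearizing on the axes}

We want to use the elementary generators of $G$, so we induce the action. Let $\widehat E=\R^n\times G/\Gamma$, and call its components {\it sheets}. The group $G$ acts linearly by $g(x,\omega)=(gx,g\omega)$. Choose coset representatives $g_\omega$, with $g_\Gamma=I$, and put
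\[ F_g(x,\omega)=\bigl(g_{g\omega}\,f_{g_{g\omega}^{-1}gg_\omega}(g_\omega^{-1}x),\ g\omega\bigr). \]
This is an action of $G$ by germs along the set of origins, and the linear part of $F_g$ is $g$. The normal subgroup $\Gamma$ preserves every sheet, and on the sheet $\omega=\Gamma$ it acts by the given germs. We omit $\omega$ from the notation. Vector operations always take place within one sheet.

Let $B$ be the set of vectors $\pm e_i$ in all the sheets.

\begin{proposition}\label{axes}
After a $C^r$ change of coordinates in each sheet, tangent to the identity, we have
\begin{equation}\label{N}
F_g(tb)=t\,gb\quad\text{for small }|t|,\qquad\text{whenever }b\in B\text{ and }gb\in B .
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{curve} applies to each axis in each sheet. So the stabilizer of $b\in B$ in $G$ has a fixed curve $\cC_b=\cC_{-b}$, and $F_g\cC_b=\cC_{gb}$ if $gb\in B$. For $x\in\cC_b$, let $\tau_b(x)$ be the average of $\langle F_gx,gb\rangle$ over the points $gb$ of the finite set $Gb\cap B$. Each term depends only on $gb$, because the stabilizer of $b$ fixes $\cC_b$.

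The function $\tau_b$ has derivative $1$ in the direction $b$. Moreover $\tau_{-b}=-\tau_b$ and $\tau_{gb}\circ F_g=\tau_b$. In each sheet put $\Theta(x)=\sum_i\tau_{e_i}^{-1}(x_i)$. Then $D\Theta(0)=I$ and $\Theta(tb)=\tau_b^{-1}(t)$, so the germs $\Theta^{-1}F_g\Theta$ satisfy (\ref{N}).
\end{proof}

We keep these coordinates. For $A\in\Lambda$, the map $F_A-A$ vanishes on the last axis and has derivative $O(|x|^\alpha)$. This gives the weighted bound
\begin{equation}\label{weight}
|F_A(x)-Ax|\le C_A\,|x|^\alpha|w|,\qquad x=(w,z).
\end{equation}

\section{Proof of Theorem \ref{B}}\label{proofB}

\subsection{Solving the equation on primitive vectors}

Let $S\subset G$ now denote the set of elementary operations $x_p\mapsto x_p\pm x_l$, $p\neq l$. Fix representatives $F_s$, $s\in S$, and $\delta>0$ such that two things hold for $|x|\le\delta$. First, $|F_sx|\le3|x|$. Second, the composition along a word of length at most $4$ is defined and depends only on its product in $G$.

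A sheet-preserving map $\Phi$ on a subset of $\widehat E$ is {\it equivariant} if $\Phi(sv)=F_s\Phi(v)$ whenever $s\in S$ and both $v$ and $sv$ are in the subset. Let $P_q$ be the set of primitive integer vectors of norm at most $q$, in all the sheets.

\begin{lemma}\label{extend}
Let $t>0$ and $q\ge2$. An equivariant map on $tP_{q-1}$ with $|\Phi|\le3^{-n}\delta$ extends to an equivariant map on $tP_q$. Each point of $P_q$ is joined to $P_{q-1}$ by at most $n$ elementary operations within $P_q$.
\end{lemma}

\begin{proof}
We drop the factor $t$. Let $P^i$ consist of the $m\in P_q$ with $|m_j|<q$ for all $j>i$. Then $P^0=P_{q-1}$ and $P^n=P_q$, and we extend from $P^{i-1}$ to $P^i$. Call the points of $P^{i-1}$ {\it old}. The other points of $P^i$ have $|m_i|=q$; call them {\it new}.

An {\it exit} from a new point $m$ is a $d\in S$ such that $dm$ is old. The exits are the operations $x_i\mapsto x_i\pm x_j$ with $m_j\ne0$, the sign being chosen to decrease $|m_i|$. As $m$ is primitive, some exit $d_0$ has $|m_j|<q$. Define
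\[ \Phi(m)=F_{d_0^{-1}}\Phi(d_0m). \]
Any other exit $d$, using the coordinate $j'$, commutes with $d_0$. The point $dd_0m$ is old, because $-q<q-|m_j|-|m_{j'}|<q$. Hence
\[ \Phi(dm)=F_{d_0^{-1}}F_d\Phi(d_0m)=F_d\Phi(m). \]
This proves equivariance between old and new points.

Now let $m$ and $sm$ both be new, where $s$ is $x_p\mapsto x_p\pm x_l$. It suffices to find exits $d$ from $m$ and $d'$ from $sm$ such that $d'sd^{-1}$ is a word $W$ of length at most $3$ leading from $dm$ to $d'sm$ through old points. For then
\[ \Phi(sm)=F_{d'^{-1}}F_W\Phi(dm)=F_sF_{d^{-1}}\Phi(dm)=F_s\Phi(m). \]

{\it Case 1: $m_l=0$.} Let $d=d'$ be any exit. Since $l\neq i$, the element $dsd^{-1}$ is a product of at most two operations which add $\pm x_l$ to another coordinate. They do not change the coordinates of $dm$.

{\it Case 2: $m_l\ne0$ and $l\ne i$.} Then $p\ne i$, since $sm$ is new. Let $d=d'$ be the exit which uses $x_l$. It commutes with $s$, and we take $W=s$.

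{\it Case 3: $l=i$.} After changing signs of coordinates, we may assume that $m_i=q$ and that $s$ is $x_p\mapsto x_p-x_i$. Then $0\le m_p\le q$.

Suppose first that $m_j\neq0$ for some $j\ne i,p$, say $m_j>0$. Let $d=d'$ be $x_i\mapsto x_i-x_j$. Then $dsd^{-1}$ is $x_p\mapsto x_p-x_i-x_j$. Starting at $dm$, the two subtractions move $x_p$ monotonically from $m_p$ to $m_p-q$. So the intermediate point is old.

Otherwise, primitivity gives $0<m_p<q$. Let $d$ be $x_i\mapsto x_i-x_p$, and let $d'$ be $x_i\mapsto x_i+x_p$. In the coordinates $(x_p,x_i)$, the map $d'sd^{-1}$ is $(a,b)\mapsto(-b,a)$. It factors as
\[ (a,b)\mapsto(a-b,b)\mapsto(a-b,a)\mapsto(-b,a). \]
At $dm$ we have $0<a,b<q$, so all these points are old.
\end{proof}

\subsection{The weighted estimate}

\begin{lemma}\label{apriori}
There are $K,\epsilon_0>0$, independent of $t$ and $q$, with the following property. Let $tq\le\epsilon_0$, and let $\Phi$ be equivariant on $tP_q$. Assume that $\Phi$ is the identity on $tB$ and that $|\Phi(v)|\le2|v|$. Then
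\begin{equation}\label{C0}
|\Phi(v)-v|\le K|v|^{1+\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\phi(v)=\Phi(v)-v$ satisfies
\begin{equation}\label{cohom}
\phi(sv)=s\phi(v)+O(|v|^{1+\alpha}).
\end{equation}
All faces of a cube are treated alike, so we work on the finite set
\[ Y_h=\{v=(w,h)\in tP_q:\ |w|\le h\}, \]
which includes all the sheets. On $Y_h$ write
\[ \phi(v)=a(v)\,v+(\psi(v),0),\qquad a(v)\in\R,\quad\psi(v)\in\R^{n-1}. \]
Let $s\in S$ preserve the last coordinate, and let $\bar s$ be its upper left block. If $v,sv\in Y_h$, then (\ref{cohom}) becomes
\begin{equation}\label{split}
\psi(sv)=\bar s\,\psi(v)+O(h^{1+\alpha}),\qquad a(sv)=a(v)+O(h^\alpha).
\end{equation}
At most $n-1$ operations $w_j\mapsto w_j\pm h$ bring a point to the region $|w|\le h/2$ without leaving $Y_h$. We call this {\it reduction}; these operations have $\bar s=I$. After reduction, any elementary operation on $w$ keeps the point in $Y_h$.

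\medskip
{\it The transverse part.} Let $v$ maximize $|\psi|$ on $Y_h$. Some elementary matrix $\bar s$ satisfies $|\bar s^2\psi(v)|\ge2|\psi(v)|$: add the largest coordinate, with a suitable sign, to another one. Reduce, apply $\bar s$, and do both again. By (\ref{split}), we get $2|\psi(v)|\le|\psi(v)|+Ch^{1+\alpha}$. Hence
\begin{equation}\label{psi}
|\psi|\le Ch^{1+\alpha}\quad\text{on }Y_h .
\end{equation}

{\it The radial part.} Take $\cA$ from Lemma \ref{expand} for $V=\R^{n-1}$. Write each of its elements as a word in elementary matrices. Choose $c\in(0,1/2)$ so that all partial products have norm at most $1/(2c)$.

Let $v\in Y_h$ and reduce it. This changes $a$ by $O(h^\alpha)$. If now $w=0$, then $v\in tB$ and $a(v)=0$.

If $0<|w|<ch$, write $\Phi(v)=(w',z')$, so that $z'=(1+a(v))h$. Apply an $A\in\cA$ which at least triples both $|w|$ and $|w'|$. Repeat until $|w|\ge ch$. The path stays in the region $|w|\le h/2$. The number of repetitions is not bounded, and this is where (\ref{weight}) is needed. It shows, for small $\epsilon_0$, that each repetition at least doubles $|w'|$ and changes $z'$ by at most $Ch^\alpha|w'|$. Since $|w'|\le2h$ throughout, the successive values of $|w'|$ add up to at most $4h$. So the total change in $a$ is $O(h^\alpha)$.

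We may therefore suppose that $ch\le|w|\le h/2$. One elementary operation takes $v$ to $(w,h')$, where $h'=h-|w|$. This point lies in $Y_{h'}$, and $h/2\le h'\le(1-c)h$. By (\ref{cohom}) and (\ref{psi}), the operation changes $a$ by $O(h^\alpha)$.

Repeating the whole procedure, we eventually reach $tB$. Thus, at the original point,
\[ |a(v)|\le C\sum_{j\ge0}(1-c)^{j\alpha}h^\alpha . \]
Together with (\ref{psi}), this proves (\ref{C0}).
\end{proof}

\begin{proposition}\label{discrete}
There is $\epsilon>0$ such that, for every $t\in(0,\epsilon]$, some equivariant map $\Phi_t$ satisfying (\ref{C0}) is defined at all points $tm$ with $m$ primitive and $|tm|\le\epsilon$.
\end{proposition}

\begin{proof}
Write each $m\in P_1$ as $gb$ with $g\in G$ and $b\in B$, and set $\Phi_t(tm)=F_g(tb)$. By (\ref{N}), the germ in $t$ of this expression does not depend on the choice. Since $P_1$ is finite, the hypotheses of Lemma \ref{apriori} hold for $q=1$ and all small $t$.

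Suppose that (\ref{C0}) holds on $tP_{q-1}$ and that $tq\le\epsilon$. Lemma \ref{extend} extends $\Phi_t$ to $tP_q$. The added points are within $n$ operations of $tP_{q-1}$, so they satisfy
\[ |\Phi_t(v)-v|\le C(K+1)|v|^{1+\alpha}\le|v|, \]
provided that $\epsilon$ is small. Lemma \ref{apriori} now restores the constant $K$, and the induction continues.
\end{proof}

\subsection{The limiting relation and a smooth plane}

We return to the sheet which carries the given action. For $|v|<\epsilon$, let $\Sigma(v)$ be the set of all limits of sequences $\Phi_{t_j}(v_j)$ with $t_j\to0$ and $v_j\to v$. Primitive vectors of large norm have dense directions, so $\Sigma(v)$ is not empty. The graph of $\Sigma$ is closed, and
\begin{equation}\label{Sigma}
|x-v|\le K|v|^{1+\alpha}\ \text{ for }x\in\Sigma(v),\qquad \Sigma(\gamma v)=f_\gamma\Sigma(v).
\end{equation}
The second formula holds for each $\gamma\in\Gamma$ on a neighborhood of $0$ depending on $\gamma$.

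Let $\cR$ be the set of $v$ for which $\Sigma(v)$ is a single point, and denote that point by $\Phi(v)$. Since the graph of $\Sigma$ is closed and bounded, $\cR$ is a $G_\delta$ set and $\Phi$ is continuous on it.

The polynomial $X^3-X-1$ has one real root greater than $1$ and two complex roots of modulus $\mu<1$. Let $g_0\in G$ be the direct sum of its companion matrix and an identity block. Let $\Pi_0$ be the real plane belonging to the complex roots.

\begin{lemma}\label{plane}
Let $g\in G$ and $\Pi=g\Pi_0$. Some disc about $0$ in $\Pi$, independent of $k$, lies in $\cR$, and $\Phi$ is $C^{k,\theta}$ on it.
\end{lemma}

\begin{proof}
Let $\gamma=gg_0^{-i}g^{-1}$ and $\lambda=\mu^{-i}$. For a suitable Euclidean norm $\|\cdot\|$ on $\Pi$, the map $\gamma|\Pi$ is a similarity of ratio $\lambda$. Also $|\gamma|\le C\lambda$ with $C$ independent of $i$. Choose $i$ so that $\gamma\in\Gamma$ and $|\gamma|\le\frac14\lambda^{1+\alpha}$. Then $f_\gamma$ satisfies (\ref{bunch}) near $0$.

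On a small disc in $\Pi$, put $\sigma_0(v)=v$ and $\sigma_{j+1}=f_\gamma\circ\sigma_j\circ\gamma^{-1}$. From (\ref{Sigma}) and (\ref{bunch}), induction gives
\[ |\sigma_j(v)-x|\le2^{-j}C\|v\|^{1+\alpha}\qquad\text{for every }x\in\Sigma(v). \]
In particular the $\sigma_j$ are defined and $O(\|v\|)$, the disc lies in $\cR$, and $\sigma_j\to\Phi$ uniformly. By Lemma \ref{disc}, the sequence is bounded in $C^{k,\theta}$.
\end{proof}

\subsection{Smoothness along segments}

The polynomial $X^{n-1}-X-1$ is irreducible over $\Q$ \cite{Se}. Its companion matrix $A_0$ is nonnegative and primitive, so it has a simple, strictly dominant eigenvalue $\lambda_0>1$. Let $u_*$ and $\zeta$ be right and left eigenvectors for $\lambda_0$, with $\zeta(u_*)=1$. The coordinates of $u_*$ are rationally independent. We regard $u_*$ as a vector in $\R^{n-1}\times\{0\}$, and set $\zeta(e_n)=0$.

A {\it good pair} consists of a vector $u=gu_*$ and a linear form $\ell(v)=(g^{-1}v)_n$, where $g\in G$.

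\begin{proposition}\label{segments}
Let $(u,\ell)$ be a good pair, and let $M\ge1$. There is $h_0>0$, independent of $k$, with the following property. Suppose that $h=|\ell(v)|\le h_0$ and $|v|<Mh$. Then there are $v_j\to v$ and $u_j\to u$ such that the segments $v_j+[-h,h]u_j$ lie in $\cR$, and the maps $\tau\mapsto\Phi(v_j+\tau u_j)$ are bounded in $C^{k,\theta}[-h,h]$, uniformly in $j$ and $v$.
\end{proposition}

\begin{proof}
Conjugation by $g$ preserves $\Gamma$, the form of (\ref{Sigma}), and Lemma \ref{plane}. So we may assume that $g=I$. Since $G$ is Zariski dense, we can choose $\Pi$ in Lemma \ref{plane} so that $\ell$ and $\zeta$ are independent on it. Pick $p,u_0\in\Pi$ with
\[ \ell(p)=1,\qquad\ell(u_0)=0,\qquad\zeta(u_0)=1 . \]
Increase $M$ so that it exceeds $N$ and $|p|+|u_0|$. Choose a power $A\in\Lambda$ of $A_0$, with dominant eigenvalue $\lambda$, such that $3M|A|\le\frac14\lambda^{1+\alpha}$. Consider the finitely many matrices
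\begin{equation}\label{gammas}
\gamma=\begin{pmatrix}A&b\\0&1\end{pmatrix}\in\Gamma,\qquad|b|\le2M|A| .
\end{equation}
Their norms are at most $3M|A|$, so the corresponding $f_\gamma$ satisfy (\ref{bunch}) near $0$. Put $u_j=\lambda^{-j}A^ju_0$. Then $u_j\to u$.

Let $z=\ell(v)=\pm h$. The matrix $A$ acts on the torus $\{\ell=z\}/zN\Z^{n-1}$. The images under $A^j$ of the segment $I_0=zp+[-h,h]u_0\subset\Pi$ have lengths tending to infinity and directions tending to $u$. By Kronecker's theorem they become arbitrarily dense in the torus. So there are $v_j\to v$ such that $v_j$ is congruent to a point of $A^jI_0$.

Fix a large $j$, and choose $y_0\in I_0$ with $A^jy_0\equiv v_j$. For $0<i\le j$ choose $y_i\equiv A^iy_0$ with $|y_i|<Mh$, taking $y_j=v_j$. Then $y_{i+1}=\gamma_iy_i$, with $\gamma_i$ as in (\ref{gammas}), and
\[ y_{i+1}+\tau u_{i+1}=\gamma_i(y_i+\lambda^{-1}\tau u_i). \]
For small $h$, the segment $y_0+[-h,h]u_0$ lies in the disc of Lemma \ref{plane}. By (\ref{Sigma}) and induction, all the segments $y_i+[-h,h]u_i$ lie in $\cR$. The maps $\sigma_i(\tau)=\Phi(y_i+\tau u_i)$ satisfy $|\sigma_i|\le Ch$ and $\sigma_{i+1}(\tau)=f_{\gamma_i}(\sigma_i(\tau/\lambda))$. Lemma \ref{disc} gives the bound.
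\end{proof}

\subsection{Smoothness of $\Phi$ near $0$}

Let $v\neq0$. The vectors $u$ of the good pairs with $\ell(v)\ne0$ are Zariski dense in $\R^n$. Indeed, if a polynomial $Q$ vanishes on them, then $g\mapsto Q(gu_*)\,(g^{-1}v)_n$ vanishes on $G$. It therefore vanishes on the irreducible variety $\SL_n$, which forces $Q=0$.

So we can choose finitely many of these $u$ such that, for each $1\le j\le k+1$, the operators $\partial_u^j$ span all partial derivatives of order $j$. Use compactness of the unit sphere. We obtain $c>0$ and a finite list of good pairs with this property: for each small $v\neq0$, Proposition \ref{segments} applies at every point of the ball $U_v$ of radius $c|v|$ about $v$, for such a spanning family taken from the list. Below we decrease $c$ finitely many times. All constants are independent of $v$.

\medskip
{\it A Lipschitz conjugacy.} By Proposition \ref{segments}, the set $\cR$ is dense near $0$, hence residual. Passing to a limit in that proposition gives a uniformly Lipschitz curve $\sigma(\tau)\in\Sigma(y+\tau u)$ for each $y\in U_v$ and each chosen $u$. Thus $|\Phi(y)-\Phi(y')|\le C|y-y'|$ whenever $y,y'\in\cR\cap U_v$ differ by a multiple of $u$.

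Take a basis of $\R^n$ among the chosen vectors. Join two points $y,y'$ near $v$ by changing one coordinate at a time in this basis. Each corner of the path is a surjective linear function of $(y,y')$. So all the corners lie in $\cR$ for a residual set of pairs, and the Lipschitz bound holds for those pairs. By continuity it holds for all pairs in $\cR\cap U_v$, after decreasing $c$.

Hence $\Phi$ extends to a continuous map near $0$, locally Lipschitz off $0$. By (\ref{Sigma}),
\begin{equation}\label{conj}
\Phi\circ\gamma=f_\gamma\circ\Phi\quad(\gamma\in\Gamma),\qquad\Phi(v)=v+O(|v|^{1+\alpha}).
\end{equation}
It remains to prove that $\Phi$ is $C^r$, since then $R=\Phi^{-1}$ solves (\ref{lin}).

\medskip
{\it The class $C^{k,\theta}$.} Proposition \ref{segments} now shows that $\Phi$ is uniformly $C^{k,\theta}$ on every chord of $U_v$ in a chosen direction $u$. By the spanning property, all its distributional derivatives of order at most $k$ are bounded.

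Let $\eta$ be a test function supported in the unit ball, and put $\eta_\rho(x)=\rho^{-n}\eta(x/\rho)$. We work in the ball concentric with $U_v$ of half the radius, with $\rho<c|v|/2$. The function $\partial_u\eta_\rho$ has integral zero on each line parallel to $u$, and $\partial_u^k\Phi$ is $\theta$-H\"older on those lines. Therefore
\[ (\partial_u^{k+1}\Phi)*\eta_\rho=(\partial_u^k\Phi)*\partial_u\eta_\rho=O(\rho^{\theta-1}). \]
If $\psi$ is any partial derivative of $\Phi$ of order $k$, the spanning property gives $(D\psi)*\eta_\rho=O(\rho^{\theta-1})$. This holds for every such $\eta$.

Now take $\int\eta=1$, and note that $\partial_\rho\eta_\rho=-\sum_i\partial_i[(x_i\eta)_\rho]$. So the derivatives of $\psi*\eta_\rho$ in both $x$ and $\rho$ are $O(\rho^{\theta-1})$. It follows that $|\psi-\psi*\eta_\rho|\le C\rho^\theta$. Taking $\rho=|y-y'|$, we obtain
\[ |\psi(y)-\psi(y')|\le C|y-y'|^\theta \]
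on $U_v$, after decreasing $c$ again.

Two nonzero points which lie in no common $U_v$ satisfy $|y-y'|\ge c\max(|y|,|y'|)$. They are joined by a chain of such balls, with a bounded number in each intervening dyadic shell. Summing a geometric series gives the same inequality for them. So the derivatives of order at most $k$ extend continuously to $0$, and $\Phi$ is $C^{k,\theta}$ near $0$. This proves the theorem when $r$ is finite and not an integer.

\medskip
{\it The case $r=\infty$.} We have shown that $\Phi$ is $C^k$ on a neighborhood of $0$ which may depend on $k$. But $h_0$ in Proposition \ref{segments} does not depend on $k$. So near each point of a fixed punctured ball there is a basis $u^1,\dots,u^n$ such that $\sum_i\partial_{u^i}^{2k}\Phi$ is bounded for every $k$. These operators are elliptic, so $\Phi$ is $C^\infty$ on that punctured ball, and hence on the whole ball.

\medskip
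{\it The case of an integer $r\ge2$.} We know that $\Phi$ is $C^{r-1,1}$. By Lemma \ref{formal}, after composing $\Phi$ with a polynomial map we may assume that the $f_\gamma$ have linear $r$-jets.

Take a good pair from our list, normalized as in the proof of Proposition \ref{segments}. Let $\Omega_h$ be the cone $\{|v|<M|\ell(v)|<Mh\}$. Each $v\in\Omega_h$ equals $\gamma v'$ for some $v'\in\Omega_h$ and some $\gamma$ in (\ref{gammas}): take for $v'$ a reduced representative of $A^{-1}v$. Differentiating (\ref{conj}) gives, almost everywhere near $v'$,
\[ (\partial_u^r\Phi)\circ\gamma=\lambda^{-r}(Df_\gamma\circ\Phi)\,\partial_u^r\Phi+E_\gamma . \]
Each term of $E_\gamma$ contains a derivative of $f_\gamma$ of order between $2$ and $r$, and only derivatives of $\Phi$ of order less than $r$. So $E_\gamma$ is continuous and vanishes at $0$. Also $\lambda^{-r}|Df_\gamma|\le\frac12$.

Thus the essential oscillation of $\partial_u^r\Phi$ at $v$ is at most half of that at $v'$. Being bounded on $\Omega_h$, it vanishes there. In the same way,
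\[ \sup_{\Omega_h}|\partial_u^r\Phi|\le2\max_\gamma\sup_{\Omega_h}|E_\gamma|\longrightarrow0\qquad\text{as }h\to0 . \]
By the spanning property, $D^r\Phi$ is continuous off $0$ and tends to zero at $0$. So $\Phi$ is $C^r$, and Theorem \ref{B} is proved. \qed

\section{Proof of Theorem \ref{A}}\label{others}

By Section \ref{linear}, we may assume that $\Gamma$ is torsion free, that (\ref{std}) holds, and that each $f_\gamma-\gamma$ is infinitely flat. If $\Gamma$ is commensurable with a $\mathrm{GL}(n,\R)$-conjugate of $\SL(n,\Z)$, then Theorem \ref{B} applies. We assume that it is not. We shall see that every vector can then be driven to $0$ at a uniform rate.

\subsection{A contracting vector field}

Let $X$ be the symmetric space of $\SL(n,\R)$. A point $y\in X$ is a Euclidean norm $|\cdot|_y$ on $\R^n$ of determinant one, and $|gv|_{gy}=|v|_y$. If $\Gamma$ is cocompact, put $Y=X$.

Otherwise, by the arithmeticity theorem \cite[Chapter IX]{Ma}, $\Gamma$ is commensurable with $\mathbf G(\Z)$ for a $\Q$-form $\mathbf G$ of the real algebraic group $\SL_n$. We pass to a neat subgroup of finite index in $\mathbf G(\Z)$. We use reduction theory in the following form, due to Leuzinger \cite{Le1}, \cite[\S3]{Le2}; see also Saper \cite{Sa}.

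\begin{enumerate}
\item[(R)] There is a $\Gamma$-invariant, locally finite family of open horoballs $B_{\mathbf P}$, indexed by the maximal proper parabolic $\Q$-subgroups $\mathbf P$, with these properties. The center of $B_{\mathbf P}$ has stabilizer $\mathbf P(\R)$. The set $Y=X\setminus\bigcup B_{\mathbf P}$ is a connected manifold with corners, and $\Gamma\backslash Y$ is compact. For $y\in Y$, the groups $\mathbf P$ with $y\in\partial B_{\mathbf P}$ have parabolic intersection.
\end{enumerate}

\begin{lemma}\label{field}
There is a smooth $\Gamma$-invariant field $Z(y,v)\in T_yX$ on $X\times(\R^n\setminus\{0\})$, homogeneous of degree $0$ in $v$, with the following properties at each $y\in Y$. The derivative of $y\mapsto\log|v|_y$ along $Z$ is at most $-2$, and $Z$ points strictly out of every $B_{\mathbf P}$ whose boundary contains $y$.
\end{lemma}

\begin{proof}
With a strict inequality, the conditions on $Z$ are open and convex. The group $\Gamma$ acts freely, properly and cocompactly on the product of $Y$ with the sphere of rays. By a partition of unity, it suffices to find $Z$ at one point $(y,v)$.

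The function $\log|v|_y$ is, up to positive scale and an additive constant, a Busemann function. The stabilizer of its center is the stabilizer of the line $\R v$. Let $H_v\in T_yX$ be the unit vector pointing to that center. Let $H_1,\dots,H_j$ point to the centers of the horoballs $B_{\mathbf P_i}$ whose boundaries contain $y$. Up to scaling, we need
\[ \langle Z,H_v\rangle>0,\qquad\langle Z,H_i\rangle<0\quad(1\le i\le j). \]
If there is no such $Z$, separation of convex sets gives a relation $c_0H_v=\sum c_iH_i$ with nonnegative coefficients, not all zero.

By (R), the $H_i$ lie in one closed Weyl chamber, which is a simplicial cone. Hence $c_0>0$, and $H_v$ lies in that cone. The stabilizer of a line is a maximal parabolic subgroup, so $H_v$ spans an edge of the cone. Edges are extremal, so $H_v=H_i$ for some $i$.

Thus $\mathbf P_i$ is the stabilizer of a line, and $\mathbf G/\mathbf P_i$ is a $\Q$-form of projective space with a rational point. By Ch\^atelet's theorem it is $\mathbb P^{n-1}$ over $\Q$. The action on it gives a $\Q$-isogeny $\mathbf G\to\mathrm{PGL}_n$, so $\mathbf G$ is $\SL_n$ over $\Q$. This is the case we excluded.
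\end{proof}

\subsection{Removing the flat terms}

Choose $\chi\in C_c^\infty(X)$ with $\sum_\gamma\chi(\gamma y)=1$ near $Y$. Define germs
\[ R_y=\sum_{\gamma\in\Gamma}\chi(\gamma y)\,\gamma^{-1}\circ f_\gamma . \]
Each $R_y-I$ is infinitely flat, and
\begin{equation}\label{Ry}
R_{\gamma y}\circ f_\gamma=\gamma\circ R_y .
\end{equation}
The graphs $y\mapsto(y,R_y(x))$ form a germ of foliation along the zero section. It is given by the equation $dv=\vartheta(y,v)\,dy$, where $\vartheta(y,v)=(\partial_yR_y)(R_y^{-1}v)$. By (\ref{Ry}), the germ $\vartheta$ is invariant under $(y,v)\mapsto(\gamma y,\gamma v)$. Since $\Gamma\backslash Y$ is compact, $\vartheta$ has an invariant integrable representative on a tube $|v|_y<\delta$ over a neighborhood of $Y$. It is infinitely flat along $v=0$, uniformly in $y$.

On this tube, for $v\ne0$, consider the flow $\varphi_t(y,v)=(y_t,v_t)$ of
\[ \dot y=Z(y,v),\qquad\dot v=\vartheta(y,v)Z(y,v). \]
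It moves points within their leaves. Let $y$ be in the interior of $Y$, and let $\delta$ be small. By Lemma \ref{field}, the point $y_t$ stays in $Y$, and $-C\le\frac{d}{dt}\log|v_t|_{y_t}\le-1$. So the orbit exists for all $t\ge0$, and
\[ |v_t|_{y_t}\le e^{-t}|v|_y,\qquad|\cdot|_y\le e^{Ct}|\cdot|_{y_t}. \]
The second inequality holds because $Z$ is bounded.

We measure derivatives in the metric $dy^2+|dv|_y^2/|v|_y^2$. This metric and $Z$ are invariant under $\Gamma$ and under dilations of $v$, which together act cocompactly over $Y$. Since $\vartheta$ is flat, the generator of the flow has bounded derivatives of every order. By Gronwall's inequality, the derivatives of $\varphi_t$ up to order $j$ are at most $C_je^{C_jt}$. Flatness then shows that the derivatives of $\dot v_t$ up to order $j$ with respect to the initial point, measured in $|\cdot|_y$, are at most
\[ C_{j,m}\,e^{(C_j'-m)t}\,|v|_y^m\qquad\text{for every }m . \]
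Therefore
\[ \Psi(y,v)=\lim_{t\to\infty}v_t=v+\int_0^\infty\dot v_t\,dt \]
is smooth, and $\Psi-v$ extends smoothly and flatly to $v=0$. By construction, $\Psi(\gamma y,\gamma v)=\gamma\Psi(y,v)$.

The map $\Psi$ is constant along the leaves. Indeed, let $W$ be tangent to a leaf. Then $D\varphi_tW$ is tangent to a leaf too, so $dv_t(W)=\vartheta(y_t,v_t)\,dy_t(W)$. The last factor grows at most exponentially, while $\vartheta(y_t,v_t)$ decays faster than every exponential. Hence $d\Psi(W)=0$.

The interior of $Y$ is connected. So the germ $R(x)=\Psi(y,R_y(x))$ does not depend on $y$, and $DR(0)=I$. By (\ref{Ry}),
\[ R(f_\gamma x)=\Psi(\gamma y,R_{\gamma y}(f_\gamma x))=\Psi(\gamma y,\gamma R_y(x))=\gamma R(x). \]
This proves Theorem \ref{A}. \qed

\section{Actions on Manifolds and Motivation}\label{manifolds}

The interest of the dimension $n$ comes from the Zimmer program. It is the dimension of the action of $\SL(n,\Z)$ on the torus, and Fisher and Melnick \cite[Conjecture 3.6]{FM} have proposed a list of all actions of lattices of $\SL(n,\R)$ on closed $n$-manifolds. The analytic classification is carried out in \cite{RHW}, with analytic linearization as a main input. Our theorems give the local model at a finite orbit without analyticity.

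\begin{corollary}
Let $n\ge3$, and let a lattice $\Gamma<\SL(n,\R)$ act by $C^\infty$ diffeomorphisms on an $n$-manifold, compact or not. Suppose that $p$ has a finite orbit. Then the stabilizer of $p$ preserves the germs at $p$ of a smooth positive density and of a flat torsion free connection. On a subgroup of finite index, the germ of the action at $p$ is either trivial or the restriction of a smooth action of $\SL(n,\R)$ by germs.
\end{corollary}

\begin{proof}
The stabilizer is a lattice, so it is linear in some chart by Theorem \ref{A}. It has no nonzero homomorphism to $\R$, so $|\det L_\gamma|=1$. Lebesgue measure and the standard connection of the chart are therefore invariant. The last statement follows from (M).
\end{proof}

\end{document}
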